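\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\mult{\operatorname{mult}}
\newcommand\vol{\operatorname{vol}}
\newcommand\ord{\operatorname{ord}}
\newcommand\hm{\hat\mu}
\newcommand\eps{\varepsilon}
\newcommand\QQ{{\mathbf Q}}
\newcommand\mm{{\mathfrak m}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\Fr{{\rm Fr}}

\begin{document}

\title[Regular Forms on Calabi-Yau Threefolds]
{On Regular Forms on Calabi-Yau Threefolds\\ in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that outside a finite set of characteristics no Calabi-Yau
threefold has a non-zero regular $1$-form, $2$-form or vector field.
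In particular, Hodge symmetry holds for all Calabi-Yau threefolds in
sufficiently large characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Over the complex numbers Hodge symmetry shows at once that a Calabi-Yau
threefold has no holomorphic forms of degree $1$ or $2$. In characteristic
$p$ this argument is not available, and already for K3 surfaces the absence of
$1$-forms is a difficult theorem of Rudakov and Shafarevich \cite{RS}.
Following van der Geer and Katsura \cite{GK} we call a smooth complete threefold
$X$ Calabi-Yau if $K_X\sim 0$ and $H^1(X,O_X)=H^2(X,O_X)=0$.
They asked whether such a threefold can carry non-zero regular $1$-forms or
$2$-forms, the latter being the same as vector fields, and their bound for
the Picard number assumes that it does not.
Lam \cite{Lam} found an example with a $1$-form in characteristic $5$, and
Addington and Bragg \cite{AB} found examples of both kinds in characteristic $3$.

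We show that this happens only in small characteristic:
{\sl there is an absolute constant $p_0$ such that every Calabi-Yau threefold in
characteristic $p>p_0$ satisfies $H^0(X,\Omega^1_X)=H^0(X,\Omega^2_X)=0$}
(Theorem \ref{main}). There is no assumption on the height, the degree or the
Picard number. The result does not follow by reduction from characteristic
$0$. No boundedness theorem over ${\bf Z}$ is known for Calabi-Yau threefolds,
and although those of finite height lift for $p>2$ \cite{Tk}, it is not known
whether the others do for large $p$.

A vector field or a $1$-form gives a quotient map $Y\to Y/G$ by a group scheme
of order $p$ with $X$ on one side. Such a map divides volumes by $p$.
In Sections 2--5 we show, in any dimension, that a gap between the successive
minima of a polarization comes from a separable fibration, and that $Y$ is
birationally homogeneous if $Y/G$ is much smaller than $Y$ in all
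directions. In Sections 6 and 7 we prove that a Calabi-Yau threefold has a minimal
model with a polarization without gaps. Section 8 combines these facts.

The idea of bounding the degree of a covering by means of Seshadri constants
on diagonal quotients comes from the work \cite{OAI} on canonical covers in
characteristic $0$. Here the group is infinitesimal, the tangent bundle need not
be semistable, and we need an estimate with the exact leading term.
Other sources are mentioned where they are used.

\section{Successive Minima}

We work over an uncountable algebraically closed field $k$ of characteristic
$p$. To avoid a hierarchy of constants we argue with sequences:
{\sl every object depends on an index, dimensions are bounded, and $p$ tends to
infinity with the index.} We pass to subsequences without mention, and
assertions are meant for large index. We write $a\lesssim b$ if $a\le Cb$ with $C$
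independent of the index, $a\approx b$ if $a\lesssim b\lesssim a$, and
$a\ll b$ if $a/b\to0$. For divisors, $A\lesssim L$ means that $CL-A$ is
pseudo-effective. The auxiliary integers $m$ and $q=p^e$ are taken large,
with $m$ sufficiently divisible, for each fixed index.
We denote the absolute Frobenius by $\Fr$.

Let $Z$ be a normal $\QQ$-factorial projective variety of dimension $N$.
A {\sl generic point} is a point $z$, with values in an algebraically closed
extension $k_1$ of $k$, which lies on no divisor defined over $k$. Subvarieties
through $z$ are defined over $k_1$, and we enlarge $k_1$ when necessary.
For a big $\QQ$-divisor $L$ let $\eps(L)=\eps(Z,L)$ be the supremum of the numbers $j/m$ such
that $mL$ separates $j$-jets at $z$. For nef $L$ this is the Seshadri constant
$\inf_{C\ni z}L\cdot C/\mult_zC$, which does not decrease under pull-back by a
generically finite map.

\begin{lemma}\label{wronski}
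The divisor $K_Z+(N+2)L/\eps(L)$ is big.
\end{lemma}
\begin{proof}
If $mL$ separates $j$-jets at $z$, the Wronskian of $r=\binom{N+j}N$ suitable
sections is a non-zero section of the determinant of the jet bundle on the smooth
locus. This determinant has class $r(mL+jK_Z/(N+1))$.
\end{proof}

Now let $L$ be ample. Choose a separating transcendence basis $y_1,\dots,y_N$
of $k(Z)$ and a monomial order in the parameters $u_i=y_i-y_i(z)$. Let
$S_m\subset{\bf N}^N$ be the set of exponents of the lowest terms of sections of $mL$.
The closure $\Delta$ of $\bigcup S_m/m$ is a convex body of volume $L^N/N!$.
For a compact set $\Delta_1$ in its interior, $S_m$ contains all lattice
points of $m\Delta_1$ for large $m$, see \cite{KK}.

\begin{lemma}\label{down}
The set $S_m$ is stable under replacing a coordinate by $0$. Hence $\Delta$ is
stable under decreasing coordinates.
\end{lemma}
\begin{proof}
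We argue as St\"ohr and Voloch \cite{SV} do for curves. Let ${\sf D}^\alpha$ be the
Hasse derivatives. We have $\alpha\notin S_m$ if and only if ${\sf D}^\alpha$ agrees on
$H^0(mL)\subset k(Z)$ with a $k(Z)$-linear combination of the ${\sf D}^\beta$ with
$\beta<\alpha$. If $\alpha_i=0$ then ${\sf D}^{ae_i}{\sf D}^\alpha={\sf D}^{\alpha+ae_i}$,
so applying ${\sf D}^{ae_i}$ to such a relation gives $\alpha+ae_i\notin S_m$.
\end{proof}

Take an order which refines the total degree. We call the widths
$w_1\le\dots\le w_N$ of $\Delta$ in the coordinate directions the
{\sl minima} of $(Z,L)$. The following is a version in characteristic $p$ of
results of Ambro-Ito \cite{AI} and Fulger-Lozovanu \cite{FL}.

\begin{proposition}\label{minima}
We have $L^N\approx w_1\cdots w_N$, and the following hold.
\begin{itemize}
\item[(a)] There are effective $\QQ$-divisors $D_1,\dots,D_N\sim_\QQ L$ with
$\mu_i=\mult_zD_i\approx w_i$ whose leading forms at $z$ are a regular sequence.
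\item[(b)] Every $d$-dimensional subvariety $W\ni z$ satisfies
$L^d\cdot W\gtrsim w_1\cdots w_d\mult_zW$, and for some $W$ the two sides are comparable.
\item[(c)] Let $\rho(m,q)$ be the rank of the subsheaf of $\Fr^e_*O(mL)$ generated
by global sections. If $m/q\to\delta$ then
$\rho(m,q)\approx q^N\prod\min(1,\delta w_i)$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{down} the body $\Delta$ lies between the simplex and the box with
sides $w_i$, and there are sections whose lowest terms are pure powers with exponent
at least $mw_i/2$. This gives the first assertion and (a).

In (b), one of $D_d,\dots,D_N$ does not contain $W$. Intersecting with it we get the
inequality by induction on $d$. The part through $z$ of the cycle
$D_{d+1}\cdots D_N$ has degree at most $L^N$ and multiplicity
$\mu_{d+1}\cdots\mu_N$, so one of its components satisfies the opposite inequality.

The number $\rho(m,q)$ is the rank of $H^0(mL)\to O_z/\mm_z^{[q]}$. It is at least the
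number of points of $S_m$ in $[0,q)^N$. Since $\mm_z^{Nq}\subset\mm_z^{[q]}$, it is at most
the number of points of $S_m$ of degree less than $Nq$.
\end{proof}

By (b) the minima are independent of the choices up to bounded factors, and
$w_1\approx\eps(L)$. Moreover, $w_N$ is comparable to the largest multiplicity at $z$
of an effective $\QQ$-divisor in the class of $L$.

\section{Slopes of Differential Forms}

A {\sl degree function} on $Z$ is a rational linear form $\gamma$ on numerical divisor
classes which is non-negative on effective divisors. It defines slopes and
Harder-Narasimhan filtrations of torsion-free sheaves. We put
$\hm(\cE)=\lim\mu_{\max}(\Fr^{e*}\cE)/p^e$. Then
$\hm(\cE\otimes\cE')\le\hm(\cE)+\hm(\cE')$. This is the theorem of
Ramanan-Ramanathan; for arbitrary $\gamma$ it is \cite[Cor.~5.6.2]{CM} applied to the
perfect closure of $k(Z)$.

For a vector bundle $\cE$ on the smooth locus, $\Fr^*\Fr_*\cE$ has a filtration
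whose quotients are subbundles of $\cE\otimes\Omega_Z^{\otimes j}$ with
$j\le N(p-1)$, see \cite{Su}. By iteration we find
\begin{equation}\label{sun}
\hm(\Fr^e_*O(mL))\le (m/q)\gamma(L)+N\max(0,\hm(\Omega_Z)).
\end{equation}
The same inequality holds for the pull-backs of these bundles to any variety with a
degree function which maps, outside codimension $2$, to the smooth locus of $Z$.

We recall from \cite{Ek} that a saturated subsheaf $\cF\subset T_Z$ closed under
brackets and $p$-th powers has a normal quotient $\pi:Z\to Z/\cF$. The quotient is regular where
$Z$ is regular and $\cF$ is a subbundle. Outside codimension $2$ we have
\begin{equation}\label{ekedahl}
\begin{gathered}
0\to\Fr^*\cF^\vee\to\pi^*\Omega_{Z/\cF}\to\Omega_Z\to\cF^\vee\to0,\\
\pi^*K_{Z/\cF}=K_Z-(p-1)c_1(\cF).
\end{gathered}
\end{equation}
We identify $\QQ$-divisors on the two sides of a purely inseparable map by pull-back.
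The next proof adapts a foliation argument used by Langer in \cite{La3}.

\begin{proposition}\label{curv}
If $-K_Z$ is pseudo-effective and $L$ is ample, then
$\hm(\Omega_Z)\lesssim\gamma(L)/\eps(L)$, uniformly in $\gamma$.
\end{proposition}
\begin{proof}
We may assume $a=\hm(\Omega_Z)>0$. Let $s_r$ be the supremum of $\hm-\mu_{\max}$ over
sheaves of rank $\le r$. Suppose $\cE$ is semistable of rank $r$ and $\Fr^*\cE$ is not.
No proper step $\cE_i$ of the Harder-Narasimhan filtration of $\Fr^*\cE$ descends, so the
canonical connection gives non-zero maps $\cE_i\to(\Fr^*\cE/\cE_i)\otimes\Omega_Z$.
Hence consecutive slopes differ by at most $s_{r-1}+a$. It follows that
$s_r\le\max(s_{r-1},r(s_{r-1}+a)/p)$, so $s_r\ll a$ for bounded $r$.

Thus $\mu_{\min}(T_Z)\le-a/2$. Since $\deg T_Z\ge0$, the maximal destabilizing
subsheaf $\cF\subset T_Z$ has slope $b\ge a/2N$. Both $\wedge^2\cF$ and $\Fr^*\cF$ have
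minimal slope $>b$, so $\cF$ is closed under brackets and $p$-th powers.
Frobenius factors through $Z/\cF$, whence $\eps(Z/\cF,L)\ge\eps(L)/p$. Lemma
\ref{wronski} and \eqref{ekedahl} now give $(p-1)b\le(N+2)p\,\gamma(L)/\eps(L)$.
\end{proof}

We shall consider purely inseparable maps $\pi:Y\to Y'$ of degree $p$ between normal
$\QQ$-factorial projective $n$-folds, of the following two kinds.
\begin{itemize}
\item[(A)] We have $K_Y\sim0$ and a regular vector field $\partial\ne0$ on $Y$ with
$\partial^p=\partial$ or $0$. It defines an action of $G=\mu_p$ or $\alpha_p$, and $Y'=Y/G$.
\item[(B)] We have $K_{Y'}\sim0$ and a line bundle $\chi$ of order $p$ on the smooth
locus of $Y'$. It defines a torsor under $G=\mu_p$, and $Y$ is the normalization of
$Y'$ in this torsor. The generator $\partial$ of the action is a rational vector field
on $Y$ without zeros in codimension $1$.
\end{itemize}
In both cases \eqref{ekedahl} shows that $-K_Y$ and $-K_{Y'}$ are effective, and that the polar
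divisor $\Pi$ of $\partial$ satisfies $(p-1)\Pi\sim-K_Y$. By Lemma \ref{wronski},
\begin{equation}\label{poles}
p\,\Pi\lesssim L/\eps(Y,L).
\end{equation}
We write $(Y\times Y)/G$ for the normal quotient by $\partial_1+\partial_2$.
It is $\QQ$-factorial, because over our field $k$ a product of $\QQ$-factorial varieties is
$\QQ$-factorial \cite{BGS}. Applying Proposition \ref{curv} to $Y$ and $Y\times Y$, and then
\eqref{ekedahl} and \eqref{poles}, we get the following.

\begin{corollary}\label{curvquot}
If $(Z,P)$ is $(Y',L)$ or $((Y\times Y)/G,\,L_1+L_2)$, where $L_1,L_2$ are the two pull-backs of $L$, then
$\hm(\Omega_Z)\lesssim\gamma(P)/\eps(Y,L)$.
\end{corollary}

\section{Gaps and Fibrations}

In characteristic $0$ a small Seshadri constant comes from a fibration
\cite{HK}. The proof differentiates in a parameter and needs generic smoothness,
which we replace by \eqref{sun}. In this section we assume, for some $0<d<N$, that
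\begin{equation}\label{gaphyp}
w_d\ll w_{d+1}\qquad\hbox{and}\qquad
\hm(\Omega_Z)\lesssim\gamma(L)/w_d\quad\hbox{for all }\gamma .
\end{equation}
We call a $d$-dimensional subvariety $W$ through a generic point $z$ {\sl small at $z$} if
$L^d\cdot W\lesssim w_1\cdots w_d\mult_zW$. Such subvarieties exist by
Proposition \ref{minima}.

\begin{lemma}\label{spread}
Let $W$ be small at $z$ and let $D\sim_\QQ L$ be effective with
$\tau=\mult_zD\gg w_d$. Then $\mult_WD\gtrsim\tau$.
\end{lemma}
\begin{proof}
Otherwise there is a $\sigma\ge3\mult_WD$ with $w_d\ll\sigma\ll\tau$.
Let $m/q\to1/\sigma$, let $s$ be an equation of $mD$, and let $z'$ be a generic
point of $W$. Let $\cG\subset\Fr^e_*O(2mL)$ be the saturation of the subsheaf
generated by global sections, and let $\rho$ be its rank.

The order of $s$ at $z'$ is at most $q/2$. Multiplying $s$ by sections of $mL$ whose lowest
exponents at $z'$ lie in $[0,q/2)^N$ we get $\rho'$ sections which are independent
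modulo $\mm_{z'}^{[q]}$, and $\rho'\approx\rho$ by Proposition \ref{minima}.
Complete them by global sections to a basis of $\cG$ at $z'$. The wedge product
defines an effective divisor $E$ of class $c_1(\cG)$ which does not contain $W$.

Put $j=\lfloor m\tau/q\rfloor-N\gg1$. Then $s\in(\mm_z^{[q]})^j$. Since $\cG$ is defined
over $k$, it is a subbundle at $z$, so $\mult_zE\ge j\rho'$. For the degree
function $\gamma=L^{d-1}\cdot W$ we get from Proposition \ref{minima}(b),
\eqref{sun} and \eqref{gaphyp}
$$
j\rho'\,w_1\cdots w_{d-1}\mult_zW\ \lesssim\ \gamma(E)\ \lesssim\ \rho\,L^d\cdot W/w_d .
$$
As $W$ is small this gives $j\lesssim1$, a contradiction.
\end{proof}

\begin{theorem}\label{gap}
There is a dominant rational map $f:Z\dashrightarrow B$ whose geometric generic
fibre $W$ is integral of dimension $d$ with $L^d\cdot W\approx w_1\cdots w_d$.
If $d=N-1$ then $W\lesssim L/w_N$.
\end{theorem}
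\begin{proof}
Let $W$ be small at $z$. By Lemma \ref{spread} we have $\mult_WD_i\gtrsim\mu_i$ for
$i>d$, which gives the last assertion. The cycle $D_{d+1}\cdots D_N$ has multiplicity
$\mu_{d+1}\cdots\mu_N$ at $z$, so $\mult_zW\lesssim1$. Thus
$L^d\cdot W\approx w_1\cdots w_d$, and $W$ is small at each of its points which is
generic in $Z$. Let $B$ be the reduced closure over $k$ of the Hilbert point $b$ of $W$ and
let $Z_1\to B$ be the universal family. We must show that the dominant map
$\pi:Z_1\to Z$ is birational. We may assume that $z$ is a generic point of $W$.

Suppose the geometric generic fibre of $\pi$ has more than one point. Then through a
new generic point $z'$ of $W$ there passes another generic member $W'$ of the family.
By Lemma \ref{spread} at $z'$ it lies in $D_{d+1}\cap\dots\cap D_N$. This is impossible,
since $W$ is a component of that intersection. So $\pi$ is purely inseparable.

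Suppose $\pi$ is not birational. Then its fibre over $z$ contains
${\rm Spec}\,k_1[x]/(x^p)$. Extend this to a formal arc in $Z_1$. It is transversal to $W$,
because $\pi|_W$ is an embedding. Let $\Sigma\to{\rm Spec}\,k_1[[x]]$ be the pull-back of
the family along the image of the arc in $B$. As $B$ lies in the Hilbert scheme,
$\Sigma$ is a non-trivial first order deformation of $W$. So $\Sigma\to Z$ is an
immersion at a new generic point $z'$ of $W$. Take the divisors $D_i$ at $z'$. For some
$i>d$ the leading form of $D_i$ is non-zero on the $(d+1)$-dimensional tangent space of
$\Sigma$. An equation of $mD_i$ then pulls back to $x^as'$ with $a\le m\mu_i$ and
$s'|_W\neq0$.

Now choose coordinates $x,v_1,\dots,v_d$ on $\Sigma$ at $z$ such that the arc is
$v=0$. Then $\mm_z$ pulls back into $(x^p,v)$. By Lemma \ref{spread} we have
$\mult_zD_i\ge c\mu_i$ with $c\approx1$. Hence $s'|_W$ vanishes at $z$ to order at least
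$m\mu_i(c-1/p)\gg mw_d$. Its divisor contradicts Proposition \ref{minima}(b).
\end{proof}

We call the fibres of $f$ the {\sl leaves} of the gap.

\begin{proposition}\label{lower}
If $m/q\to\delta$ with $w_d\ll1/\delta\ll w_{d+1}$, then
$$\rho(m,q)\ge(1-o(1))\,q^N\delta^d\,L^d\cdot W/d!\,.$$
\end{proposition}
\begin{proof}
Choose the separating basis with $y_{d+1},\dots,y_N\in k(B)$. Write exponents as
$(\alpha,\beta)\in{\bf N}^d\times{\bf N}^{N-d}$ and compare first $\beta$ and then $\alpha$,
both by orders refining the degree. Let $\Delta'$ be the resulting body.
By Lemma \ref{down} its projection to ${\bf R}^d$ is its slice $\beta=0$. This is the body
$\Delta_0$ of $L|_W$, which has volume $L^d\cdot W/d!$ and diameter $\lesssim w_d$.
Let $b_i$ be the widths of $\Delta'$ in the other directions.

Put $\tau=w_{d+1}$. Vanishing to order $m\tau$ along $W$ imposes at least as many
conditions as vanishing to this order at $z$. Counting exponents we find
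$$
\vol(\Delta_0)\prod\min(b_i,\tau)\gtrsim w_1\cdots w_d\,\tau^{N-d},
$$
so $b_i\gtrsim w_{d+1}\gg1/\delta$ for all $i$. By convexity $\Delta'$ contains
$(1-o(1))\Delta_0\times[0,1/\delta]^{N-d}$. Since sections with distinct exponents in
$[0,q)^N$ are independent modulo $\mm_z^{[q]}$, the result follows.
\end{proof}

\section{Group Schemes of Order $p$}

Let $\pi:Y\to Y'$ be as in (A) or (B), with an ample $\QQ$-divisor $L$.

\begin{theorem}\label{homog}
Assume $w_n(Y',L)\ll w_1(Y,L)$. Then both $Y$ and $Y'$ have a birational self-map over
$k_1$ which is not defined over $k$.
\end{theorem}

Before the proof we establish two lemmas. We normalize $\eps(Y,L)\approx1$ and put
$x=w_n(Y',L)\ll1$. Let $v$ be the volume of $L$ on $Y'$. On $Y$ and $Y'$ we use the degree
function given by intersecting with $L^{n-1}$ on $Y'$, so $\deg L=v$.

Fix a generic point $y\in Y$ with image $y'$. Let $\sigma:\tilde Y\to Y$ be the
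normalization in $k_1(Y)$ of the blow-up of $Y'$ at $y'$, and let $E$ be the pull-back of
the exceptional divisor. We extend the valuation $\mult_{y'}$ to $k_1(Y)$. By Proposition
\ref{minima}(b) an effective divisor $D$ satisfies $\deg D\gtrsim(v/x)\mult_{y'}D$. So for small
$c\approx1$ we get a degree function on $\tilde Y$ by putting
$\tilde\gamma(\sigma^*D+jE)=\deg D+cjv/x$.

\begin{lemma}\label{blowup}
If $\cE$ is a torsion-free sheaf of bounded rank on $Y$, defined over $k$, then for a suitable
$c\approx1$ we have $\hm_{\tilde\gamma}(\sigma^*\cE)\le\hm(\cE)$.
\end{lemma}
\begin{proof}
Let $\cL\to\cE'=\wedge^r\Fr^{e*}\cE$ be a subsheaf of rank one over $k_1$ which vanishes at
$y$ with valuation $j$. Its conjugates over $k$ span a saturated subsheaf $\cF\subset\cE'$
of bounded rank $h$. This subsheaf is defined over $k$, hence is a subbundle at $y$.
The wedge product of $\cL$ with $h-1$ independent conjugates defines an effective divisor of
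degree $\deg\cF-h\deg\cL$ and multiplicity $\ge j$. Therefore
$\deg\cL+cjv/x\le\mu_{\max}(\cE')\le rq\,\hm(\cE)$. The left side is the degree of the
saturation of $\cL$ on $\tilde Y$.
\end{proof}

Let $Z=(Y\times Y)/G$, polarized by $P=L_1+L_2$.

\begin{lemma}\label{upper}
If $m/q\to\delta$ with $1\ll\delta\ll1/x$, then on $Z$ we have
$$\rho(m,q)\le(1+o(1))\,q^{2n}(2\delta)^nv/n!\,.$$
\end{lemma}
\begin{proof}
In case (A) let $V=H^0(Z,mP)$. In case (B) let $V$ be the subspace of sections coming
from the torsor of $\chi\boxtimes\chi^{-1}$, of which $Z$ is the normalization.
Multiplying by a fixed section of the conductor, we see that it suffices to bound the
rank $\rho$ of the subsheaf of $\cE=\Fr^e_*O_Z(mP)$ generated by $V$.

Let $U\subset Y'$ be a small dense open set. Over $U\times U$ the variety $Z$ is a
$G$-torsor which is trivial on the diagonal. Let $\Gamma=G\times U$ be the preimage of the
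diagonal and let $Q\subset H^0(\Gamma,\cE|_\Gamma)$ be the $O(G)$-module generated by $V$.
We claim that
\begin{equation}\label{module}
\dim Q\le ph,\qquad\hbox{where }\ h=(1+o(1))\,q^{2n}(2\delta)^nv/n!\,.
\end{equation}
In case (B) the module $Q$ lies in the direct sum, over $i\in{\bf Z}/p$, of the spaces of
sections on the smooth locus of $Y'$ of the bundles
$${\mathcal B}=\Fr^{e*}\Fr^e_*(O(mL)\otimes\chi^{-i})\otimes O(mL)\otimes\chi^i .$$
In case (A) we pull back $\Fr^e_*O_{Y\times Y}(mP)$ along the graph of the action
$G\times Y_{\rm sm}\to Y\times Y$. Then $Q$ embeds in the space of sections of this bundle
which are killed by $\partial_1+\partial_2$, an operator which acts $O$-linearly on it. Filter by the
powers of the maximal ideal of $O(G)$. Each of the $p$ graded pieces of $Q$ embeds in the space
of sections of the reflexive hull of
$${\mathcal B}=\pi_*\big(\Fr^{e*}\Fr^e_*O_Y(mL)\otimes O_Y(mL)\big)^G .$$
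In both cases ${\mathcal B}$ has rank $q^n$, and
$\mu_{\max}({\mathcal B})\le(2m+O(q))v$ by \eqref{sun}, Proposition \ref{curv} and Corollary
\ref{curvquot}. By Langer \cite[Thm.~3.3]{La2}, a torsion-free sheaf of rank $r$ with
$\mu_{\max}\le aH^n$, where $H$ is very ample and $a\ge0$, has at most
$rH^n\binom{a+\log(r+1)+n}{n}$ independent sections. Since $\delta\gg1$, this proves \eqref{module}.

Now restrict $\cE$ to the slice $Y=\{y\}\times Y\to Z$. Take $\rho$ elements of $V$ which
are generically independent. The preimage in $Y$ of a general smooth arc through $y'$ is a
smooth arc with a parameter $t$ of valuation $1/p$. Its subscheme $t^p=0$ is
$G\times\{y'\}\subset\Gamma$. Let $t^{a_1},\dots,t^{a_\rho}$ be the elementary divisors of
our sections on this arc. By \eqref{module} we have $\sum(p-a_i)\le ph$. So their wedge
product has valuation at least $\rho-h$, and on $\tilde Y$ they span a saturated subsheaf of
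rank $\rho$ and degree at least $c(\rho-h)v/x$.

On the other hand, \eqref{ekedahl} shows that on the slice $\Omega_Z$ is an extension of a subsheaf of
$O^n\oplus\Omega_Y$ by $O(p\Pi)$, and this is an extension of bundles near $y$. By
Lemma \ref{blowup} and \eqref{poles} its pull-back to $\tilde Y$ has $\hm\lesssim v$.
Then \eqref{sun} gives $c(\rho-h)v/x\lesssim\rho\delta v$, that is,
$\rho-h\lesssim\rho\delta x\ll\rho$.
\end{proof}

\begin{proof}[Proof of the theorem]
Let $d$ be the number of minima of $(Z,P)$ which are $\lesssim x$. Choose $\delta$ with
$1\ll\delta\ll1/x$ such that the other minima are $\gg1/\delta$. If $0<d<2n$ then
\eqref{gaphyp} holds by Corollary \ref{curvquot}, and we let $W$ be the leaf through a
generic point. Otherwise we let $W$ be this point or $Z$. By Lemma \ref{upper} together with
Proposition \ref{lower}, or Proposition \ref{minima}(c) in the extreme cases, we have
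$\delta^dP^d\cdot W\lesssim\delta^nv$.

Let $d'$ be the dimension of the image of $W$ under one of the two projections to $Y'$.
The fibres of this projection are subvarieties of $Y$ through generic points, so they have
degree $\gtrsim1$. The image has degree $\gtrsim v/x^{n-d'}$. Hence
$\delta^{d-d'}\lesssim(\delta x)^{n-d'}$, which forces $d=d'=n$.

Let $d_1,d_2$ be the degrees of the two projections $W\to Y'$. The Khovanskii-Teissier
inequality, Proposition \ref{lower} and Lemma \ref{upper} give
$$
(d_1^{1/n}+d_2^{1/n})^nv\le P^n\cdot W\le(1+o(1))\,2^nv .
$$
So $d_1=d_2=1$. Thus the image of $W$ in $Y'\times Y'$ is the graph of a birational map.
So is its preimage in $Y\times Y$, which is generically the base change of $W$ by $\pi$ along either
projection. These graphs pass through generic points, so they are not defined over $k$.
\end{proof}

\section{Regular Surfaces}

Here $\kappa$ is a finite separable extension of $k(t)$ and $W$ is a regular,
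geometrically integral, projective surface over $\kappa$. The bundle $\Omega_{W/k}$ has rank
$3$ and determinant $K_W$, and Riemann-Roch gives $12\chi(O_W)=K_W^2+c_2(\Omega_{W/k})$.
The minimal model program and abundance hold for such surfaces \cite{Ta}. We also use that
for $p\ge5$ a regular curve of genus one is smooth over its field of constants \cite{PW}.
For a bundle $\cE$ of rank $r$ on a smooth surface put $\Delta(\cE)=2rc_2-(r-1)c_1^2$.
By Langer \cite[Thms.~3.2, 5.1]{La1}, for nef $L\not\equiv0$ we have $\Delta(\cE)\ge0$ if $\cE$ is
strongly semistable, and in general
\begin{equation}\label{bog}
L^2\Delta(\cE)+r^2(\hm(\cE)-\mu(\cE))(\hm(\cE^\vee)+\mu(\cE))\ge0 .
\end{equation}
We apply these inequalities to $W$ by passing to a resolution of $W_{\bar\kappa}$.

\begin{lemma}\label{hodge}
Let ${\mathcal X}$ be a normal flat proper curve over an excellent discrete valuation ring $R$ of
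characteristic $p\ge5$, with smooth generic fibre of genus one. Let $\beta\ne0$ be a regular
differential on this fibre, let $g_2,g_3$ be the Weierstrass invariants of the Jacobian with
respect to $\beta$, and put $b=-\min(\frac14\ord g_2,\frac16\ord g_3)$.
Then the divisor of $\beta$ as a section of $\omega_{{\mathcal X}/R}$ is at least $b$ times the
closed fibre.
\end{lemma}
\begin{proof}
After a finite separable extension the curve has a semistable Weierstrass model, on
which equality holds. This model has canonical singularities, so the inequality holds on the
normalized base change of ${\mathcal X}$. The dualizing sheaf of the latter is contained in the
base change of $\omega_{{\mathcal X}/R}$.
\end{proof}

The next lemma replaces the theory of wild fibres over perfect fields, for which see \cite{KU}.

\begin{lemma}\label{wild}
Let $g:W\to\Gamma$ be a relatively minimal fibration of genus one. Assume that $K_W$ is an
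effective divisor, numerically $a$ times a geometric fibre with $a\lesssim1$. Write the fibre
over a point $P$ as $m\Phi$ with $\Phi$ primitive. Then $H^0(O_\Phi)=\kappa(P)$, and if $m>1$ then
$K_W\ge\frac m3\Phi$. In particular $a=0$ or $a\ge1/3$, and the points with a multiple fibre have
bounded total degree.
\end{lemma}
\begin{proof}
On the generic fibre $\Omega_{W/k}$ is an extension of trivial bundles. So it is strongly
semistable for the fibre class, and $\chi(O_W)\ge0$. Put $O_j=O_W(-j\Phi)$. For $0<j\le m$ we have
$\chi(O_j)\ge0$ and $h^2(O_j)=h^0(K_W+j\Phi)\le1+a+\deg P$. Hence $h^1(O_j)\lesssim\deg P$, and
\begin{equation}\label{length}
H^0(O_0/O_j)\ \hbox{ has bounded length over }O_{\Gamma,P}.
\end{equation}

Consider the multiplicative spectral sequence of the filtration $(O_j)_{j\in{\bf Z}}$.
Its $r$-th page consists of a graded subring $B_r\subset\bigoplus_jH^0(O_j/O_{j+1})$ and a graded
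$B_r$-module $M_r$, a quotient of $\bigoplus_jH^1(O_j/O_{j+1})$. The differential
$d_r:B_r\to M_r$ has degree $r$. A non-zero section of a numerically trivial line bundle on
$\Phi$ has no zeros, so non-zero homogeneous elements of $B_r$ are invertible. The theorem on formal
functions gives $B_\infty=\kappa(P)[s^{\pm1}]$, where $s$ is a parameter at $P$ and has degree $m$.
Since $B_r^p\subset B_{pr}$, the rank of $B_r$ over $B_\infty$ is a power of $p$. In the same
way $H^0(O_\Phi)$ is purely inseparable over $\kappa(P)$, so \eqref{length} gives the first assertion.

Let $r$ be the last index with $d_r\ne0$, and $r=0$ if there is none. If $r>0$ and $r'=\min(r,m)$,
the elements of $B_r$ with degrees in $[0,r')$ contribute at least $pr'/m$ to the length of
$H^0(O_0/O_{r'})$. So $r\ll m$.

As $\chi(O_j/O_{j+1})=0$, the modules $B_r$ and $M_r$ have the same rank over $B_\infty$. Thus for $r>0$ the module
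$M_r$ is free of rank one over $B_r$, and $d_r\ne0$ implies $\dim(M_r)_{j+r}=\dim(B_r)_j$ for all $j$.
Therefore $M_\infty={\rm Coker}\,d_r$ is concentrated in degrees $\equiv r\pmod m$. This also holds for $r=0$.

Write $K_W=c\Phi$ near $\Phi$. The map $H^1(O_{-c-1}/O_{-c})\to H^1(O_{-c-j}/O_{-c})$ is dual to
$H^0(O_{j\Phi})\to H^0(O_\Phi)$, so it is non-zero for all $j\ge1$. Hence $M_\infty\ne0$ in degree
$-c-1$. It follows that $m$ divides $c+1+r$, and $c\ge m/3$ if $m>1$.
\end{proof}

\begin{lemma}\label{smooth}
Assume that $K_W\sim0$ and that $\hm(\Omega_{W/k})\lesssim1$ with respect to an ample $\QQ$-divisor $L$ with
$L^2\approx1$. Then $W$ is smooth, hence geometrically a K3 surface or an abelian surface.
\end{lemma}
\begin{proof}
The non-smooth locus is the zero locus of $dt\in H^0(\Omega_{W/k})$. In the residue field of each of its points
$t$ is a $p$-th power, so these points have degree at least $p$. Let $R$ be the divisor of zeros of $dt$.
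Then $R\cdot L\lesssim1$, so $R^2\lesssim1$ by the index theorem. Let $\cE$ be the reflexive hull of
$\Omega_{W/k}/O(R)$ and let $\ell$ be the colength over $\kappa$ of this quotient in $\cE$. By
\eqref{bog} we have $4c_2(\cE)\ge R^2-O(1)$, so
$$
24\ge12\chi(O_W)=c_2(\cE)+\ell-R^2\ge\ell-O(1).
$$
Thus $\ell<p$, which means $\ell=0$.

So $\cF={\rm Ker}\,dt$ is a subbundle of $T_{W/k}$ and $W'=W/\cF$ is a regular surface.
The normal bundle $O(-R)$ of $\cF$ descends by the Bott connection to a line bundle $N$ on $W'$, and
$K_{W'}\equiv(p-1)N$ by \eqref{ekedahl}. Suppose $R\ne0$. Then $K_{W'}$ is not nef. There is no integral curve $C$ with
$K_{W'}\cdot C/h^0(O_C)\in\{-1,-2\}$, so $W'$ is a del Pezzo surface. But then
$(p-1)^2\le K_{W'}^2\le R^2\lesssim1$, which is absurd. So $dt$ has no zeros.
\end{proof}

\begin{lemma}\label{alpha}
Let $F$ be an elliptic curve, an abelian surface or a K3 surface over an algebraically closed field,
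with an ample $\QQ$-divisor $L$. Then every effective $D\sim_\QQ L$ has multiplicity
$\lesssim w_{\dim F}(F,L)$ at every point.
\end{lemma}
\begin{proof}
In the first two cases we translate the point to a generic one. For a K3 surface we normalize
$\eps(L)=1$, so that $w_2\approx L^2\ge1$. Write $D=N+D'$, where $N$ collects the components of degree
$<1/50$. A non-zero effective integral divisor with non-negative square moves, so it has degree $\ge1$. As the Picard
number is at most $22$, the support of $N$ is therefore an ADE configuration of rank $\le21$.

A point of multiplicity $\mu$ on a component $C$ of $D'$ satisfies
$\mu(\mu-1)\le C^2+2\le(L\cdot C)^2+2$. So the multiplicities of $D'$, and the sum of its coefficients,
are $\lesssim L^2$. Finally $-N^2\le N\cdot D'=L\cdot D'-D'^2\lesssim(L^2)^2$, so the coefficients of $N$ are
$\lesssim L^2$ as well.
\end{proof}

\section{Polarizations of Calabi-Yau Threefolds}

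Let $X$ be a Calabi-Yau threefold with volume form $\omega$. We use resolution of singularities
\cite{CP} and the minimal model program for klt threefolds in characteristic $p>5$ \cite{BW}.
A {\sl model} of $X$ is a projective $\QQ$-factorial terminal threefold isomorphic to $X$ in codimension $1$.
Models exist, and we identify their divisors. Let $M$ be a big divisor. Running the program for a small
multiple of $M$ and taking a crepant terminal modification, we get a model on which the positive part of $M$ is nef. Adding a
small ample divisor we may thus {\sl replace $M$ by an ample divisor on a model}. This changes the volume, $\eps$ and
the largest multiplicity at a generic point arbitrarily little. A pencil without fixed part
becomes nef on some model. We also write $X$ for the model in use.

\begin{lemma}\label{rigid}
{\rm(a)} Every rational map from $X$ to an abelian variety is constant, and every birational self-map of
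$X$ over $k_1$ is defined over $k$.

{\rm(b)} If $X$ is birational to a torsor under an abelian variety ${\mathcal A}$ over a subfield of $k(X)$, then
${\mathcal A}^\vee$ contains no elliptic curve which is constant or has a rational point of order $p$.
\end{lemma}
\begin{proof}
Since $H^1(O_X)=0$, the Albanese variety is trivial and divisor classes are defined over $k$.
For $H$ ample on a model the group ${\rm Aut}(X,H)$ is linear algebraic. It is finite because $X$ is not ruled.
A birational self-map $\phi$ is an isomorphism in codimension $1$. So it is a point of the finite $k$-scheme of
polarized isomorphisms between the ample models of $\phi^*H$ and $H$. This proves (a).

A constant elliptic curve in ${\mathcal A}^\vee$ maps non-trivially to ${\mathcal A}$, and its translations contradict (a).
An elliptic curve with a point of order $p$ gives a rational map from $X$ to the Igusa curve, which has
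positive genus for $p\ge13$ \cite[Ch.~12]{KM}. So $j$ is constant. The twist is trivial because it fixes a point of
order $p$.
\end{proof}

From now on $Z$ denotes a model of $X$, or one of the varieties $Y,Y'$ in (A) or (B), where a model
of $X$ plays the role of $Y$ in case (A) and of $Y'$ in case (B). Given a dominant rational map $f:Z\dashrightarrow B$ to
a surface, we choose $B$ smooth and such that no divisor of $Z$ maps to a point. For a divisor $H$ on a base $B$ we write
$H_Z$ for its pull-back as a Weil divisor on $Z$.

\begin{proposition}\label{curves}
Let $L$ be ample on $Z$ with $w_1\approx1\ll w_2$, and let $f:Z\dashrightarrow B$ be the fibration of Theorem \ref{gap}.
There is an ample $\QQ$-divisor $H$ on $B$ with $\eps(H)\ge1$ and $H_Z\lesssim L/w_2$. The map $f$ and the
induced fibration of $X$ are morphisms near their general fibres, and these fibres are smooth of genus one.
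\end{proposition}
\begin{proof}
Let $F$ be the generic fibre and $d=L\cdot F\approx1$. On the normalized graph of $f$ we form the nef divisor
$H_0=f_*(L^2)$ and the sheaf $\cF=f_*O(mL)$. Proposition \ref{minima}(b), applied to preimages of curves,
gives $\eps(H_0)\gtrsim w_2$. By Riemann-Roch the quotient $c_1(\cF)/{\rm rk}\,\cF$ is asymptotic to $mH_0/2d$.

Let $m/q\to1/2d$. No section of $mL|_F$ vanishes to order $q$ at a point, and $f$ is separable. So
$f^*\Fr^e_*\cF\to\Fr^e_*O_Z(mL)$ is injective. For $\Fr^e_*\cF$ the quotient $c_1/{\rm rk}$ equals
$c_1(\cF)/(q\,{\rm rk}\,\cF)+(q-1)K_B/2q$. As \eqref{sun} and Proposition \ref{curv} hold for all degree
functions, we obtain
$$(H_0/4d^2+K_B/2)_Z\lesssim L .$$
By Lemma \ref{wronski} we have $-K_B\lesssim H_0/w_2$, so $(H_0)_Z\lesssim L$. We take for $H$ a small ample
perturbation of $H_0/\eps(H_0)$.

Let $V\to Z$ be a resolution on which $f$ is a morphism. We claim that
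\begin{equation}\label{genus}
K_V\cdot F\le5H_Z\cdot F .
\end{equation}
Averaging general members we find $\Theta\sim_\QQ5f^*H$ with $(V,\Theta)$ klt. Run the program for $K_V+\Theta$ over
$Z$. Suppose a step contracts a divisor $E$ which dominates $B$. A general contracted curve $\ell$ moves on the
normalization $E^\nu$, and it is negative on both $K+\Theta$ and $E$. But $(K+E+\Theta)|_{E^\nu}$ is
pseudo-effective, by adjunction and Lemma \ref{wronski} for the pull-back of $H$ to a resolution of $E$.
This is a contradiction. So the program does not change the general fibre, and
\eqref{genus} follows from the negativity lemma on the last model and $K_Z\cdot F\le0$.

Since $H_Z\cdot F\ll1$, we get $K_V\cdot F\in\{-2,0\}$. Now let $\tilde X\to X$ resolve the induced map to $B$, or
to $B^{(p)}$ if $Z=Y$ in case (B). Let $F_X$ be the cycle on $\tilde X$ obtained from $F$ by pull-back or
push-forward. The argument for \eqref{genus} gives
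$0\le K_{\tilde X}\cdot F_X\le5p\,H_Z\cdot F\ll p$, while \eqref{ekedahl} gives
$K_{\tilde X}\cdot F_X\equiv K_V\cdot F\pmod{p-1}$. So both numbers vanish. As $X$ is terminal, no exceptional
divisor dominates $B$, and the assertions follow.
\end{proof}

Next let $A$ be the class of a pencil on $X$, given by a function $t$ with $k(t)$ algebraically closed in $k(X)$.
Let $\tilde W$ be the minimal resolution of the normalized generic member and let $W$ be its minimal model over
$k(t)$. The form $\omega$ makes $K_{\tilde W}$ and $K_W$ effective, and curves outside their supports correspond to divisors of
$X$. By adjunction $A|_{\tilde W}-K_{\tilde W}$ is effective.

\begin{proposition}\label{pencil}
Let $L$ be ample on $X$ with $\eps(L)\approx1$, $L^2\cdot A\approx1$ and $K_{\tilde W}\cdot L\lesssim1$.
\begin{itemize}
\item[(a)] If $K_{\tilde W}\cdot L\ll1$ then $K_W\sim0$.
\item[(b)] If $K_W\sim0$ then on some model the pencil is a morphism with generic fibre $W$. This fibre is smooth, and
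$L|_W$ is ample with $(L|_W)^2\approx1\approx\eps(L|_W)$.
\end{itemize}
\end{proposition}
\begin{proof}
In (a) the index theorem gives $K_W^2=0$. If $K_W\ne0$ then $K_W\equiv aF$ for a fibration of genus one.
As $L\cdot F\gtrsim1$ we get $0<a\ll1$, contrary to Lemma \ref{wild}.

In (b) take a model on which $A$ is nef. If there were base points, then on the generic fibre of a resolution
$A$ would be a non-zero nef divisor supported on the canonical divisor. This is impossible, since that divisor is contracted in $W$.
So the pencil is a morphism, and its generic fibre is $W$. The divisor $L|_W$ is the push-forward of
$L|_{\tilde W}$. Hence it is ample, its Seshadri constant is at least $\eps(L)$, and its square is at most
$L^2\cdot A+(K_{\tilde W}\cdot L)^2$. Now apply Proposition \ref{curv} with $\gamma(D)=D|_W\cdot L|_W$, and then Lemma \ref{smooth}.
\end{proof}

The following proposition allows us to shrink the base of such a fibration without shrinking the fibre.

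\begin{proposition}\label{shrink}
Let $f:Z\dashrightarrow B$ be a morphism near its generic fibre $F$, which is smooth and geometrically one of the varieties in Lemma \ref{alpha}.
Let $H$ be ample on $B$ with $\eps(H)\ge1$. Let $L$ be ample on $F$ and on some model, and compute
$L^2\cdot H_Z$ there. Put
$$
\lambda=\sup\{u: L-uH_Z\hbox{ is big}\},\qquad M_s=L-(\lambda-s)H_Z\quad(0<s\le\lambda).
$$
Then $\vol(M_s)\le3s\,L^2\cdot H_Z$. There is a $C\approx1$ such that for $s\ge Cw_{\dim F}(F,L)$ the sections of
$mM_s$ span $H^0(F,mL)$ over $k(B)$, and $\eps(M_s)\gtrsim\eps(L|_F)$.
\end{proposition}
\begin{proof}
Restriction to preimages of general very ample divisors on $B$ shows that $\vol(M_s)$ increases with rate at most
$3L^2\cdot H_Z$. This gives the first assertion.

Let $V\to B$ be a resolution with generic fibre $F$ and put $\sigma=w_{\dim F}(F,L)$. By Lemma \ref{alpha} there are
a rational $\alpha\approx1/\sigma$ and, for small $s_0>0$, an effective $\Theta\sim_\QQ\alpha M_{s_0}$ whose
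multiplicities on the geometric fibre are less than $1$. We let $\Theta$ also denote its strict transform on $V$, and
we may assume that its index is prime to $p$. Then $(F,\Theta|_F)$ is geometrically $F$-pure and
$K_F+\Theta|_F$ is ample. Under these conditions $f_*O(m(K_{V/B}+\Theta))$ is weakly positive by Ejiri
\cite[Thm.~1.1]{Ej}. As $K_B+4H$ is big, the sections of multiples of $K_Z+\Theta+4H_Z$ span the
sections on $F$ over $k(B)$. We may omit $K_Z$, because $-K_Z$ is effective and does not meet $F$.
Multiplying by sections of multiples of $H$ we see that
$\eps(\Theta+5H_Z)\gtrsim\min(\alpha\,\eps(L|_F),1)$. This proves the assertions for $s\ge s_0+5/\alpha$.
\end{proof}

These propositions lead to the following theorem.

\begin{theorem}\label{round}
Some model of $X$ carries an ample $\QQ$-divisor all of whose minima are $\approx1$.
\end{theorem}
\begin{proof}
Choose a model and an ample $L$ such that $L^3/\eps(L)^3$ is at most twice the infimum over all choices, and
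normalize $w_1\approx1$. Suppose $L^3\gg1$. Then $w_d\approx1\ll w_{d+1}$ for $d=1$ or $2$, and Theorem
\ref{gap} applies by Proposition \ref{curv}.

If $d=1$ we take $H$ from Proposition \ref{curves}. If $d=2$ the leaves form a pencil $A\lesssim L/w_3$. Then
$K_{\tilde W}\cdot L\le A^2\cdot L\ll1$, so Proposition \ref{pencil} applies, and we let $H$ be a point of ${\bf P}^1$.
In both cases $\lambda\gg1$ and $L^2\cdot H_Z\ll L^3$. Proposition \ref{shrink} with $s\approx1$ gives a
divisor with $\eps\gtrsim1$ and volume $\ll L^3$. This contradicts the choice of $L$.
\end{proof}

\section{Regular Forms and Vector Fields}

\begin{theorem}\label{main}
There is a constant $p_0$ such that every Calabi-Yau threefold $X$ over a field of characteristic $p>p_0$ satisfies
$$H^0(X,\Omega_X^1)=H^0(X,\Omega^2_X)=H^0(X,T_X)=0 .$$
\end{theorem}

We may extend the ground field. If the theorem is false, there is a sequence of counterexamples with $p\to\infty$. We choose
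$L$ as in Theorem \ref{round}. By Theorem \ref{homog} and Lemma \ref{rigid}, in cases (A) and (B) we have
\begin{equation}\label{key}
w_1(Y,M)\lesssim w_3(Y',M)\quad\hbox{for every ample $M$ on every model.}
\end{equation}
We need one more lemma.

\begin{lemma}\label{sum}
Let $f:X\dashrightarrow B$ be a morphism near its general fibre $F$, a smooth curve of genus one. Let $A_0$ be an abelian surface
in the smooth locus of some model with $0<A_0\cdot F<p$. Then a regular $1$-form which vanishes on $F$ vanishes on $A_0$, and a
regular vector field which is tangent to $A_0$ vanishes on $A_0$.
\end{lemma}
\begin{proof}
The map $A_0\dashrightarrow B$ is generically \'etale of degree $r=A_0\cdot F$. The sum of the points in a fibre
defines $\psi:B\dashrightarrow A_0$, which is constant by Lemma \ref{rigid}. Regular forms and vector fields on $A_0$ are
translation invariant. A form $\eta$ as in the lemma equals $f^*\eta_B$, and
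$0=\psi^*(\eta|_{A_0})=r\eta_B$. A vector field $\partial$ descends to a field $\partial_B$, and
$0=\psi_*\partial_B=r\,\partial|_{A_0}$.
\end{proof}

\begin{proof}[Proof of the theorem for $1$-forms]
By \cite[\S4]{GK} we have $H^0(\Omega^1_X)\cong{\rm Pic}(X)[p]\otimes k$. So there is a line bundle $\chi$ of order $p$, with
logarithmic form $\eta$, and we are in case (B) with $Y'=X$. The minima of $(Y,L)$ are $\gtrsim1$ and their product is $\approx p$.
By \eqref{key} we have $w_d\approx1\ll w_{d+1}$ on $Y$ for $d=1$ or $2$. Let $F$ be a leaf. It has
bounded degree and $\eps(X,L)\approx1$, so it maps birationally to its image in $X$.

\smallskip
{\sl Step 1. The leaves satisfy the hypotheses of Proposition \ref{shrink} on $Y$.}
For $d=1$ this is Proposition \ref{curves}. Let $d=2$. The leaves form a pencil $F\lesssim L/p$, given by a function
$t\notin k(X)$. The polar divisor of $\partial t$ is at most $2F+\Pi\lesssim L/p$. If $\partial t$ were
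non-constant on a leaf, its level curves would have degree $\ll1$. So $\partial$ preserves $k(t)$, and there is a non-zero
$t_1\in k(t)$ with $\partial t_1=t_1$. The function $t_1^p\in k(t^p)$ is not a $p$-th power on $X$, but its divisor on $X$ is
divisible by $p$. Hence the pencil $t^p$ on $X$ has two members $pT_0$ and $pT_\infty$ with $T_0,T_\infty$ integral divisors, and
$pT_0\lesssim L$.

Over the smooth locus of $X$ this pencil is resolved by blowing up $T_0\cap T_\infty$. The dualizing sheaf of the blow-up is given by the
exceptional divisor, which agrees with $T_0$ on the generic member. Thus
$K_{\tilde W}\cdot L\le T_0\cdot pT_0\cdot L\lesssim1/p$. By Proposition \ref{pencil} the pencil has a smooth K3 or abelian
generic fibre on some model. The generic fibre on $Y$ is its base change.

For both values of $d$ the bundle $\chi$ is trivial on $F$, the minima of $(F,L)$ are $\approx1$, and $\lambda\gg1$.

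\smallskip
{\sl Step 2. A second fibration.} Choose $R\gg1$ with $R\ll\min(\lambda,p)$ and put $M=M_{\lambda/R}$. Since
$\lambda L^2\cdot H_Y\le\vol(Y,L)$, Proposition \ref{shrink} gives
$$
L/R\lesssim M\lesssim L,\qquad\eps(Y,M)\gtrsim1,\qquad\vol(X,M)\lesssim1/R .
$$
We replace $M$ by an ample divisor on a model. This preserves the inequalities, as $L$ is movable. By \eqref{key} the minima of
$(X,M)$ satisfy $w_3\approx1$, and so $w_1\ll1$. Let $A$ be a leaf of the first gap. As in the proof of Theorem \ref{round}, applied to $M/w_1$, it is
on some model a smooth curve of genus one, a K3 surface or an abelian surface. Its degree is $\ll1$, so it does not
lift to $Y$. Thus $\chi|_A$ has order $p$ and $\eta|_A\ne0$. This excludes K3 surfaces, and Lemma \ref{rigid}(b) excludes curves. So $A$ is
an abelian surface with $(M|_A)^2\approx w_1^2$ and $A\lesssim M\lesssim L$.

\smallskip
{\sl Step 3. The contradiction.} If $d=2$, the two pencils differ because $\chi|_F$ is trivial. So $T_0|_A$ is a non-zero effective
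divisor on an abelian surface. It moves, hence its $M$-degree is $\gtrsim w_1$. From $pT_0\lesssim RM$ we get
$pw_1\lesssim Rw_1^2$, which is absurd.

If $d=1$ then $A\cdot F\lesssim1$, so Lemma \ref{sum} gives $A\cdot F=0$. Then the curves $F$ in $A$ are the translates of an elliptic
curve, and $\chi|_A$ is a rational point of order $p$ on the elliptic curve $(A/F)^\vee\subset A^\vee$. This contradicts Lemma
\ref{rigid}(b).
\end{proof}

\begin{proof}[Proof of the theorem for vector fields and $2$-forms]
We have $T_X\cong\Omega_X^2$. If $H^0(T_X)\ne0$, this restricted Lie algebra contains a $\partial\ne0$ with
$\partial^p=\partial$ or $0$, and we are in case (A) with $Y=X$. The minima $w_i$ of $(Y',L)$ have product $\approx1/p$, and
$w_3\approx1$ by \eqref{key}. So $w_d\ll w_{d+1}\approx1$ for $d=1$ or $2$. By Corollary \ref{curvquot} and Theorem \ref{gap} we get
a fibration of $Y'$ whose leaves have degree $\approx1/p$. They do not lift to $X$, since $\eps(X,L)\approx1$. So the composite
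$f:X\dashrightarrow B$ has integral geometric generic fibre of degree $\approx1$, and $\partial$ is tangent to it.

\smallskip
{\sl Case 1: $d=1$.} By Proposition \ref{curves}, applied to $pL$ on $Y'$, the generic fibre is a smooth curve of genus one and
$H_X\lesssim L$. Let $\beta$ be the relative differential dual to $\partial$ and write $\omega=\alpha\wedge\beta$, with $\alpha$ a
rational $2$-form on $B$. The generic fibre of $Y'$ is the Frobenius twist of that of $X$. It carries the differential
$\beta^{(p)}$, with invariants $g_2^p,g_3^p$. Under \eqref{ekedahl} the form $\alpha\wedge\beta^{(p)}$ corresponds to
$\omega\otimes\partial^{\otimes(1-p)}$, so it has no zeros in codimension $1$ on $Y'$.

Let $b=\sum b_PP$ be the $\QQ$-divisor on $B$ given by the numbers of Lemma \ref{hodge}, and let $b^+$ be its positive part. The class of $b$ is
nef, since $12b$ is the moving part of the pencil $(g_2^3:g_3^2)$. If a divisor of $X$ dominates $P$, then Lemma
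\ref{hodge} for $X$ and for $Y'$ gives
$$-\ord_P\alpha\ge\max(b_P,pb_P)=b_P+(p-1)b_P^+ .$$
All other curves $P$ have degree $0$ with respect to $H_0=f_*(L^2)$. Therefore, by Lemma \ref{wronski},
$$(p-1)\,b^+\cdot H_0\le-K_B\cdot H_0\le4H\cdot H_0=4H_X\cdot L^2\lesssim1 .$$
The polar divisors of $g_2$ and $g_3$ are at most $6b^+$, whereas a moving divisor on $X$ has degree $\gtrsim1$. So $g_2$ and $g_3$
are constant. This contradicts Lemma \ref{rigid}(b).

\smallskip
In the remaining cases $d=2$. The leaves give a pencil $A\lesssim L$ on $X$ with $L^2\cdot A\approx1$ and
$K_{\tilde W}\cdot L\le A^2\cdot L\lesssim1$. We distinguish the three possibilities for its minimal generic member $W$ over $\kappa=k(t)$.

\smallskip
{\sl Case 2: $K_W^2>0$.} On a model where $A$ is nef we have $A^3\ge K_W^2\ge1$. On a common resolution $A^2\cdot L\lesssim1$, so
$L\lesssim A$ by Siu's inequality $\vol(A-cL)\ge A^3-3cA^2\cdot L$. Hence for some integer $r\approx1$ the multiples $qrA$
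separate $12q$-jets at any two points of a dense open set. Applying the trace of Frobenius as in \cite{MS}, we see that
$|K_X+rA|$ is birational. So $X$ is birational to a hypersurface of bounded degree in ${\bf P}^4$.

We stratify the parameter space of these hypersurfaces over ${\bf Z}$ and resolve singularities over the generic points of
characteristic $0$. This shows that for large $p$ the variety $X$ is birational to a smooth projective threefold with the Hodge
numbers of a complex one. Now $h^0(\Omega^2)$ and $h^2(O)$ are birational invariants of smooth complete varieties, the latter by \cite{CR}.
So $h^0(\Omega^2_X)=h^2(O_X)=0$, a contradiction.

\smallskip
{\sl Case 3: $K_W^2=0$ and $K_W\ne0$.} There is a fibration $g:W\to\Gamma$ of genus one with $K_W\equiv aF$. From
$aL\cdot F\lesssim1$, $L\cdot F\gtrsim1$ and Lemma \ref{wild} we get $a\approx1\approx L\cdot F$. The field $\partial$ is regular outside $K_W$, so it
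descends to $\Gamma$. It is non-zero there, since otherwise $F/G$ would have degree $\approx1/p\ll w_1$. As this field on $\Gamma$ lifts
to the generic fibre, the Kodaira-Spencer class vanishes and $\partial j=0$. So $j$ is constant on $\Gamma$ or has degree at least $p$.

By Lemma \ref{hodge} we have $K_{W/\Gamma}=g^*(b+b')$ with $b'\ge0$ and $\deg b=\frac1{12}\deg j$. Here $\deg(b+b')\le a+2$.
Hence $j$ is constant. The Jacobian becomes a constant curve $E$ on a tame covering $\Gamma_1\to\Gamma$ of degree $\le6$, ramified only where
$b_P\notin{\bf Z}$. At such a point the fibre is multiple or $b'_P\ge1/6$. So by Lemma \ref{wild} the genus of $\Gamma_1$ is bounded.
In particular it is less than $(p-1)/2$, and $\Gamma_1$ is smooth by Tate's theorem on genus change. The relatively minimal regular model $W_1$ of the
base change satisfies the hypotheses of Lemma \ref{wild} too, since $K_{W_1/\Gamma_1}$ is at most the pull-back of $K_{W/\Gamma}$.

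The curve $E$ acts on $W_1$. So every reduced fibre $\Phi$ is an orbit, hence regular, and by Lemma \ref{wild} it is smooth over $\kappa(P)$.
If $\Phi$ lies in the divisor of $\omega$, as the multiple fibres do, then $\deg P<p$ and $\Phi$ is smooth over $\kappa$. It follows that
$W_1$ is smooth over $\kappa$, that is, $dt$ has no zeros on $W_1$.

Let $\partial_0$ generate the action of $E$, and let $\xi=\iota_\partial\omega$. This $2$-form is regular on the smooth complete variety $X$, hence on
$W_1$. We have $\iota_{\partial_0}\xi=\varphi\,dt$ with $\varphi\ne0$. The function $\varphi$ is regular on $W_1$, so it has no zeros.
Now take a fibre $\Phi$ lying over the support of $K_W$. Its valuation has positive discrepancy over $X$, so its centre on $X$ has dimension
at most $1$. Hence $\xi$ restricts to zero in $\Omega^2_{\Phi/k}$. Since $\partial_0$ is tangent to $\Phi$ and $dt|_\Phi\ne0$, we get
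$\varphi|_\Phi=0$, a contradiction.

\smallskip
{\sl Case 4: $K_W\sim0$.} By Proposition \ref{pencil} the surface $W$ is the smooth generic fibre of a morphism. It carries the vector field
$\partial$, so it is abelian by \cite{RS}. Then $W/G$ is an abelian surface on which $L$ has square $\approx1/p$ and Seshadri constant
$\gtrsim w_1$. Its largest minimum is therefore $\lesssim w_2\ll1$.

We apply Proposition \ref{shrink} on $Y'$, where $\lambda\approx1$. Choose $R\gg1$ with $R\ll1/w_2$ and put $M=M_{\lambda/R}$. An effective divisor
of class $M$ contains a generic fibre with multiplicity at most $\lambda/R$. The rest of it has multiplicity $\lesssim w_2$ at the points of this fibre.
So, after replacing $M$ by an ample divisor on a model, we have $w_3(Y',M)\lesssim1/R$. The sections of multiples of $M_{\lambda/2R}$
already span those on the fibre. Hence $\vol(X,M)\gtrsim1/R$, and moving curves in $W$ have $M$-degree $\gtrsim1$.

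As $L/R\lesssim M\lesssim L$, the inequality \eqref{key} shows that the minima of $(X,M)$ are comparable to $1/R,1,1$. By Proposition
\ref{curves} the leaves $F$ of this gap form a fibration of genus one with $M\cdot F\approx1/R$. They do not lie in the members of $A$, so
$0<A\cdot F\lesssim R\,M\cdot F\approx1$. This contradicts Lemma \ref{sum} and finishes the proof.
\end{proof}

\begin{corollary}
Let $X$ be a Calabi-Yau threefold over an algebraically closed field $k$ of characteristic $p>p_0$. Then $h^{i,j}(X)=h^{j,i}(X)$ for all $i,j$.
The automorphism group scheme of $X$ is \'etale and ${\rm Pic}(X)$ has no $p$-torsion. The map
$NS(X)\otimes k\to H^1(X,\Omega^1_X)$ is injective, so $\rho(X)\le h^{1,1}(X)$.
\end{corollary}
\begin{proof}
Hodge symmetry follows from the theorem and Serre duality. The Lie algebra of the automorphism group scheme is $H^0(T_X)$.
The other assertions are proved in \cite[\S4]{GK} under the hypothesis $H^0(\Omega_X^1)=H^0(\Omega_X^2)=0$.
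\end{proof}

\section{Questions}

Our argument gives no value for $p_0$. What is the smallest one? By \cite{Lam} it is at least $5$.

Do Calabi-Yau $n$-folds have no regular $1$-forms and no vector fields when $p$ is large in terms of $n$? Sections 2--5 apply in every dimension,
but Theorem \ref{round} and Section 8 use the classification of surfaces.

The other question of \cite{GK}, whether all Calabi-Yau varieties of a given dimension lift to characteristic $0$ when $p$ is large, is not
settled here, even for threefolds.

\begin{thebibliography}{BGS}

\bibitem[AB]{AB} N.\ Addington, D.\ Bragg: Hodge numbers are not derived invariants in positive characteristic. arXiv:2106.09949.

\bibitem[AI]{AI} F.\ Ambro, A.\ Ito: Successive minima of line bundles. Adv.\ Math.\ 365 (2020).

\bibitem[BW]{BW} C.\ Birkar, J.\ Waldron: Existence of Mori fibre spaces for 3-folds in char $p$. Adv.\ Math.\ 313 (2017).

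\bibitem[BGS]{BGS} S.\ Boissi\`ere, O.\ Gabber, O.\ Serman: Sur le produit de vari\'et\'es localement factorielles ou $\QQ$-factorielles. Preprint, 2011.

\bibitem[CR]{CR} A.\ Chatzistamatiou, K.\ R\"ulling: Higher direct images of the structure sheaf in positive characteristic. Algebra Number Theory 5 (2011).

\bibitem[CM]{CM} H.\ Chen, A.\ Moriwaki: Arakelov geometry over adelic curves. Lecture Notes in Math.\ 2258; numbering as in arXiv:1903.10798.

\bibitem[CP]{CP} V.\ Cossart, O.\ Piltant: Resolution of singularities of threefolds in positive characteristic I, II. J.\ Algebra 320 (2008), 321 (2009).

\bibitem[Ej]{Ej} S.\ Ejiri: Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers. J.\ Algebraic Geom.\ 26 (2017).

\bibitem[Ek]{Ek} T.\ Ekedahl: Foliations and inseparable morphisms. Proc.\ Sympos.\ Pure Math.\ 46, Part 2 (1987).

\bibitem[FL]{FL} M.\ Fulger, V.\ Lozovanu: Infinitesimal successive minima, partial jets and convex geometry. arXiv:2503.11042.

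\bibitem[GK]{GK} G.\ van der Geer, T.\ Katsura: On the height of Calabi-Yau varieties in positive characteristic. arXiv:math/0302023.

\bibitem[HK]{HK} J.-M.\ Hwang, J.\ Keum: Seshadri-exceptional foliations. Math.\ Ann.\ 325 (2003).

\bibitem[KU]{KU} T.\ Katsura, K.\ Ueno: On elliptic surfaces in characteristic $p$. Math.\ Ann.\ 272 (1985).

\bibitem[KM]{KM} N.\ Katz, B.\ Mazur: Arithmetic moduli of elliptic curves. Princeton University Press, 1985.

\bibitem[KK]{KK} K.\ Kaveh, A.\ Khovanskii: Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory. Ann.\ of Math.\ 176 (2012).

\bibitem[Lam]{Lam} Y.\ H.\ J.\ Lam: Calabi-Yau threefolds over finite fields and torsion in cohomologies. arXiv:2009.09951.

\bibitem[La1]{La1} A.\ Langer: Semistable sheaves in positive characteristic. Ann.\ of Math.\ 159 (2004).

\bibitem[La2]{La2} A.\ Langer: Moduli spaces of sheaves in mixed characteristic. Duke Math.\ J.\ 124 (2004).

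\bibitem[La3]{La3} A.\ Langer: Generic positivity and foliations in positive characteristic. Adv.\ Math.\ 277 (2015).

\bibitem[MS]{MS} M.\ Musta\c t\u a, K.\ Schwede: A Frobenius variant of Seshadri constants. Math.\ Ann.\ 358 (2014).

\bibitem[OAI]{OAI} OpenAI: Uniform pluricanonical Iitaka fibrations. Preprint, 2026, github.com/openai/math.

\bibitem[PW]{PW} Zs.\ Patakfalvi, J.\ Waldron: Singularities of general fibers and the LMMP. Amer.\ J.\ Math.\ 144 (2022).

\bibitem[RS]{RS} A.\ N.\ Rudakov, I.\ R.\ Shafarevich: Inseparable morphisms of algebraic surfaces. Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ 40 (1976).

\bibitem[SV]{SV} K.-O.\ St\"ohr, J.\ F.\ Voloch: Weierstrass points and curves over finite fields. Proc.\ London Math.\ Soc.\ 52 (1986).

\bibitem[Su]{Su} X.\ Sun: Direct images of bundles under Frobenius morphism. Invent.\ Math.\ 173 (2008).

\bibitem[Tk]{Tk} T.\ Takamatsu: On the Witt liftability of quasi-$F$-split Calabi-Yau varieties. arXiv:2610.38427.

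\bibitem[Ta]{Ta} H.\ Tanaka: Minimal model program for excellent surfaces. Ann.\ Inst.\ Fourier 68 (2018); Abundance theorem for surfaces over imperfect fields. Math.\ Z.\ 295 (2020).

\end{thebibliography}

\end{document}
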